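\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\parhead}[1]{\par\medskip\noindent\textbf{#1}\hspace{0.5em}\ignorespaces}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\K}{\mathbb K}
\newcommand{\vc}[1]{\boldsymbol{#1}}
\newcommand{\xc}{\operatorname{xc}}
\newcommand{\rk}{\operatorname{rk}^{+}}
\title{Extension complexity of rational polytopes\\ depends on the field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
The extension complexity of a polytope is the least number of inequalities in a linear system whose solution set projects onto it. It has been open whether, for a rational polytope, this number can always be attained with rational coefficients. We show that it cannot. We give a polynomial-time reduction that turns a quadratic system into a rational polytope and an integer $k$. For every field $\K\subseteq\R$, the polytope has a formulation over $\K$ with $k$ inequalities exactly when the system has a solution with coordinates in $\K\cap[0,1]$. The reduction passes through \emph{nonnegative rank}, and its new step is exact: a nonnegative integer $m\times n$ matrix without zero rows yields a polytope whose extension complexity, over every such field, is the nonnegative rank of the matrix plus $36m+2n$. It follows that every real algebraic number is needed by some rational polytope, that computing extension complexity from an inequality description is $\exists\R$-hard, and that deciding rational extension complexity is equivalent to Hilbert's tenth problem over $\Q$. If the announced negative solution of that problem is correct, rational extension complexity is not computable.
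\end{abstract}

\section{Introduction}
For a polytope $P\subseteq\R^d$, consider descriptions of the form
\[
 P=\{\vc x\in\R^d:\text{ some }\vc w\in\R^e\text{ satisfies }
 E(\vc x,\vc w)=\vc c\text{ and }G(\vc x,\vc w)\ge\vc g\},
\]
where $E$ and $G$ are linear maps. Such a system is an \emph{extended formulation} of $P$, and its \emph{size} is its number of inequalities. Given a subfield $\K$ of $\R$, let $\xc_\K(P)$ be the least size of a formulation with coefficients in $\K$. The number $\xc_\R(P)$ is the \emph{extension complexity} of $P$. Suppose that $P$ is rational. Is $\xc_\Q(P)=\xc_\R(P)$?

Yannakakis's theorem \cite{Yannakakis} identifies $\xc_\K(P)$ with the nonnegative rank over $\K$ of the \emph{slack matrix} of $P$, which lists the value of each facet inequality at each vertex. Some rational matrices have a smaller nonnegative rank over $\R$ than over $\Q$ \cite{CKMSW,ShitovField}. Slack matrices, however, are special: their columns must generate every nonnegative vector in their span \cite{GGKPRT}. Aprile, Averkov, Di Summa, and Hojny \cite[Section~1.1]{AADH} note that the matrix examples are not known to come from polyhedra, and record the question for rational polyhedra as open.

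For example, the cross-polytope $\{\vc x:\sum_i|x_i|\le1\}$ has $2^d$ facets. It also has the formulation
\[
 \vc x=\vc w^+-\vc w^-,\qquad \sum_i(w_i^++w_i^-)=1,\qquad \vc w^+,\vc w^-\ge\vc0,
\]
which has size $2d$ and is rational. We show that the savings obtained from extra variables can instead hinge on the solution of an arbitrary polynomial system.

\begin{theorem}[Main result]\label{thm:main}
There is a polynomial-time algorithm that, given polynomials $f_1,\ldots,f_e\in\Q[x_1,\ldots,x_q]$ of degree at most two, computes an inequality description of a rational polytope $P$ and an integer $k$ with the following property. For every subfield $\K$ of $\R$ we have $\xc_\K(P)\ge k$, with equality if and only if the polynomials have a common zero in $(\K\cap[0,1])^q$.
\end{theorem}

The single equation $2x^2=1$ therefore gives a rational polytope with $\xc_\Q(P)>\xc_\R(P)$, and the question has a negative answer.

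The proof consists of two reductions, with nonnegative rank between them. Section~\ref{sec:overview} explains both informally, and Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:first} turns equations into a matrix. Section~\ref{sec:second}, which contains the new construction, turns any matrix into a polytope. Section~\ref{sec:main} assembles the two and draws the consequences. The appendices contain the proofs not given in the main text.

\parhead{Conditional undecidability consequence.}
We also show that deciding $\xc_\Q(P)\le k$ is many-one equivalent to deciding whether an integer polynomial has a rational zero. A preprint of OpenAI \cite{H10} announces that the latter problem is undecidable. If so, $\xc_\Q$ is not computable, although $\xc_\R$ is. Only Corollary~\ref{cor:conditional} uses this announcement.

\parhead{Related work.}
Cohen and Rothblum \cite{CR} asked whether nonnegative rank is the same over $\Q$ and over $\R$. Chistikov, Kiefer, Maru\v si\'c, Shirmohammadi, and Worrell \cite{CKMSW} and Shitov \cite{ShitovField} showed that it is not. Vavasis \cite{Vavasis} proved that nonnegative rank is NP-hard, and Shitov \cite{ShitovUniv} proved a universality theorem for it. Our first reduction is a version of that theorem and uses Shitov's four-row gadget \cite{ShitovEasy,ShitovUniv}. We claim no novelty for its statement, and include a short proof to keep the paper self-contained. All these results concern general matrices. We know of no earlier way to transfer them to polytopes.

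One idea comes from Cadilhac's reduction of rational solvability to stratifiability of semilinear sets \cite{Cadilhac}. It is that collinearity conditions force an unknown linear form to be an evaluation. That paper also has a way to pass from a condition on a designated part of an object to a condition on all of it. Each generator receives its own adjustable coordinate; these coordinates settle everything outside the designated part, and a further gadget makes them vanish on that part. Our second reduction treats the rows of a matrix analogously. The new difficulty is that every inequality counts, so the adjustable coordinates must be obtained at no cost. A similar passage from partial to total instances occurs in DNF minimization \cite{AHMPS}. Our lower bound uses fooling sets, in particular the one for the cube \cite{FKPT}.

\section{Overview of the two reductions}\label{sec:overview}

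\parhead{The intermediate factorization problem.}
The \emph{nonnegative rank} $\rk_\K(M)$ of a nonnegative matrix $M$ is the least $r$ such that $M=UV$, where $U$ has $r$ columns and both factors have nonnegative entries in $\K$. The intermediate problem asks whether this rank is at most a given integer.

\subsection{First reduction: from equations to nonnegative rank}

\parhead{Recovering a root from a line.}
Take $f=2x^2-1$, and let $u$ be a linear form on polynomials of degree at most two with $u[1]=1$. If the points $(u[1],u[x])$ and $(u[x],u[x^2])$ lie on the line of slope $c$ through the origin, then $u$ is evaluation at $c$. The linear condition $u[f]=0$ then says that $2c^2=1$. For $c\in[0,1]$, collinearity is a condition on inner products of nonnegative vectors:
\[
 \bigl(u[\mu],\,1-u[x\mu]\bigr)\cdot(c,1)=1\qquad(\mu=1,x).
\]

\parhead{Recording inner products in a matrix.}
A block matrix $\left(\begin{smallmatrix}\mathrm{Id}&Y\\X&Z\end{smallmatrix}\right)$ has the rank of its identity block exactly when $Z=XY$. We place the unknown vectors in $X$ and $Y$ and the required inner products in $Z$. This leaves some entries unspecified. Each of them is then replaced by four extra rows and columns, which let a factorization choose its value.

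\subsection{Second reduction: from nonnegative rank to extension complexity}

\parhead{Why a matrix does not yet give a polytope.}
Let $M$ be an $m\times n$ matrix. It is the table of values of the forms $(M\vc\beta)_j$ at the unit vectors. A factorization $M=UV$ with $r<m$ lets us impose all $m$ inequalities $M\vc\beta\ge\vc0$ more cheaply, by writing
\[
 M\vc\beta=U\vc h,\qquad \vc h\ge\vc0.
\]
This system imposes too much, and the set it describes depends on $U$. Adding $\vc\beta\ge\vc0$ removes the dependence, but also makes $M\vc\beta\ge\vc0$ redundant. We need a polytope that benefits from every factorization without depending on any of them.

\parhead{Giving each row its own correction.}
Introduce a coordinate $\tau\ge0$, require only $\beta_p\ge-\tau$, and write
\[
 M\vc\beta=U\vc h+\vc\lambda,
\]
where the corrections $\lambda_j$ are nonnegative and of order $\tau$. If $M\vc\beta\ge\vc0$, we can round $\vc\beta$ to a nonnegative vector $\vc\beta'$, take $\vc h=V\vc\beta'$, and let $\vc\lambda$ absorb the error. The dependence on $U$ disappears. At the unit vectors, where $\tau=0$, the corrections vanish, so a factorization is still required there. The trouble is that the inequalities $\vc\lambda\ge\vc0$ cost as much as the inequalities they replace.

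\parhead{Obtaining the corrections at no cost.}
The square $0\le a,b\le\rho$ needs four inequalities. It is also the projection of the four McCormick inequalities \cite{McCormick}
\begin{equation}\label{eq:square}
 \lambda\ge0,\qquad \lambda\ge a+b-\rho,\qquad \lambda\le a,\qquad \lambda\le b.
\end{equation}
Here $\lambda$ ranges over an interval whose length is the distance from $(a,b)$ to the boundary of the square. A square that must be paid for anyway thus provides a free correction, as long as the point stays away from its boundary.

\parhead{Keeping one of three squares away from its boundary.}
We give each row three squares, one in each of three groups. In group $i$, every point must stay at distance at least $\theta_i$ from the boundary, where $\theta_i$ is a coordinate that may be negative. One equation makes $\theta_1+\theta_2+\theta_3$ a large multiple of $\tau$. Some group then has enough room for all the corrections.

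It remains to prove that these auxiliary inequalities cannot be described more cheaply. To test group $i$, we let group $i-1$ provide the room and shrink group $i+1$ to zero. Of any two groups, one then vanishes while the other is tested. This yields a fooling set with one entry for each auxiliary inequality, and no term of a factorization that covers such an entry can help with $M$.

\section{Preliminaries}\label{sec:prelim}
Throughout, $\K$ is a subfield of $\R$. We write $[m]=\{1,\ldots,m\}$, $\vc1$ for the all-ones vector, and $\vc e_\iota$ for a unit vector. Inequalities between vectors are coordinatewise.

A factorization $M=UV$ with inner dimension $r$ writes $M$ as a sum of $r$ \emph{terms}, each a nonnegative column times a nonnegative row. Two positions $(j,p)$ and $(j',p')$ of $M$ are \emph{incompatible} if $M_{jp'}M_{j'p}=0$. No term is positive at both of them, since it would then be positive at $(j,p')$ and $(j',p)$. A \emph{fooling set} is a set of pairwise incompatible positions at which $M$ is positive. The same observation shows that $\rk_\K$ is additive on block-diagonal matrices. It is also unchanged when a column is multiplied by a positive rational.

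We use two standard facts. Both are reproved in Appendix~\ref{app:standard}, the first to make the role of the field explicit.

\begin{lemma}[Yannakakis \cite{Yannakakis}]\label{lem:yannakakis}
Let $P$ be a rational polytope. Take finitely many rational points $\vc z_p\in P$, and finitely many rational affine functions $\varphi_j$ that are nonnegative on $P$ and each vanish somewhere on $P$. Then the matrix $S=(\varphi_j(\vc z_p))$ satisfies $\rk_\K(S)\le\xc_\K(P)$. Equality holds if $\dim P\ge1$, the $\varphi_j$ define the facets, and the $\vc z_p$ are the vertices.
\end{lemma}

\begin{lemma}[Fooling set of the cube \cite{FKPT}]\label{lem:cube}
One can assign to each of the $2N$ functions $\varphi\in\{y_l,\,1-y_l:l\in[N]\}$ a vertex $\vc y_\varphi\in\{0,1\}^N$ such that $\varphi(\vc y_\varphi)=1$, and $\varphi(\vc y_{\varphi'})\,\varphi'(\vc y_\varphi)=0$ whenever $\varphi\ne\varphi'$.
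\end{lemma}

The reductions start from the following problem.
\begin{quote}
\textbf{Bounded solvability of quadratic systems over $\K$}\par\smallskip
\textbf{Input:} Polynomials $f_1,\ldots,f_e\in\Q[x_1,\ldots,x_q]$ of degree at most two.\par\smallskip
\textbf{Question:} Do they have a common zero in $(\K\cap[0,1])^q$?
\end{quote}
When the answer is yes, we call the system \emph{solvable over $\K$}.

\section{From quadratic systems to nonnegative rank}\label{sec:first}

\begin{theorem}[First reduction]\label{thm:first}
From a quadratic system one can compute in polynomial time a nonnegative integer matrix $M$ without zero rows and an integer $k_0$ such that, for every $\K$, we have $\rk_\K(M)\ge k_0$, with equality if and only if the system is solvable over $\K$.
\end{theorem}

A \emph{partial matrix} has two kinds of entries: nonnegative integers, and \emph{free} entries, each carrying a positive integer bound $B$. A \emph{completion over $\K$} gives every free entry a value in $\K\cap[0,B]$.

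\begin{proof}
Section~\ref{sec:partial} builds a partial matrix of polynomial size and an index set $I$. By Lemma~\ref{lem:completion}, the least nonnegative rank of a completion is at least $|I|$, with equality exactly when the system is solvable. Apply Lemma~\ref{lem:free} to the free entries one at a time. Each application removes one free entry and raises this least rank by exactly four. If there were $F$ free entries, the resulting matrix $M$ has the required property with $k_0=|I|+4F$. Every row of $M$ contains an entry equal to $1$.
\end{proof}

\subsection{Making a completion equivalent to a root}\label{sec:partial}
Clear denominators, so that each equation $f=\sum_\mu f_\mu\mu$ has integer coefficients. Here $\mu$ ranges over the monomials of degree at most two. Put $f_\mu^\pm=\max(\pm f_\mu,0)$. The set $I$ consists of two indices $\mu,\bar\mu$ for each such monomial and three further indices $\mathsf a,\mathsf b,\mathsf c$. Below, $i$ ranges over $[q]$, $\nu$ ranges over $\{1,x_1,\ldots,x_q\}$, and each occurrence of $\star$ is a separate free entry with bound $1$.

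Let $X$ be the partial matrix with the rows
\[
 \vc r=\vc e_{\mathsf c}+\sum_\mu(\star\vc e_\mu+\star\vc e_{\bar\mu}),
 \qquad
 \vc r_{i\nu}=\vc e_{\mathsf c}+\star\vc e_{\mathsf a}+\star\vc e_{\mathsf b}
 \quad(\text{each }i,\nu).
\]
Let $Y$ have the columns listed below. The table also prescribes some entries of a matrix $Z$, whose rows are indexed by the rows of $X$ and whose columns are indexed by the columns of $Y$.
\[
\begin{array}{cl|l|l}
 &\text{column of }Y&\text{one for each}&\text{prescribed entries of }Z\\\hline
 \text{(i)}&\vc e_\mu\text{ for the monomial }\mu=1&&1\text{ in row }\vc r\\
 \text{(ii)}&\vc e_\mu+\vc e_{\bar\mu}&\mu&1\text{ in row }\vc r\\
 \text{(iii)}&\sum_\mu(f_\mu^+\vc e_\mu+f_\mu^-\vc e_{\bar\mu})&\text{equation }f&\sum_\mu f_\mu^-\text{ in row }\vc r\\
 \text{(iv)}&\vc e_{\mathsf a}+\vc e_\nu+\star\vc e_{\mathsf c}&i,\nu&1\text{ in rows }\vc r\text{ and }\vc r_{i\nu}\\
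 \text{(v)}&\vc e_{\mathsf b}+\vc e_{\overline{x_i\nu}}+\star\vc e_{\mathsf c}&i,\nu&1\text{ in rows }\vc r\text{ and }\vc r_{i\nu}\\
 \text{(vi)}&\star\vc e_{\mathsf a}+\vc e_{\mathsf b}&i&1\text{ in every row }\vc r_{i\nu}
\end{array}
\]
All other entries of $Z$ are free, with bound $B=3+\sum_f\sum_\mu|f_\mu|$. With $\mathrm{Id}$ the identity matrix on $I$, put
\[
 A=\begin{pmatrix}\mathrm{Id}&Y\\X&Z\end{pmatrix}.
\]

\begin{lemma}\label{lem:completion}
Every completion of $A$ over $\K$ has nonnegative rank at least $|I|$. Some completion has nonnegative rank $|I|$ over $\K$ if and only if the system is solvable over $\K$.
\end{lemma}

Columns (i)--(v) copy the values of one linear form into the rows $\vc r_{i\nu}$, and the columns (vi) impose collinearity. Appendix~\ref{app:completion} gives the verification.

\subsection{Removing a free entry}
Let $A(\gamma)$ be a nonnegative matrix over $\K$ in which one entry, at position $(j,p)$, is a parameter $\gamma\in[0,B]$. Obtain $A'$ from $A(B)$ by adding four rows and four columns as follows, with zeros in all new positions not shown:
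\begin{equation}\label{eq:gadget}
\begin{array}{c|c|cccc}
 &p&\multicolumn{4}{c}{\text{new columns}}\\\hline
 j&B&1&1&1&1\\\hline
 &B&1&1&0&0\\
 \text{new}&0&0&1&1&0\\
 \text{rows}&0&0&0&1&1\\
 &0&1&0&0&1
\end{array}
\end{equation}

\begin{lemma}[after Shitov \cite{ShitovEasy}]\label{lem:free}
We have $\rk_\K(A')=4+\min\{\rk_\K(A(\gamma)):\gamma\in\K\cap[0,B]\}$.
\end{lemma}
The proof is in Appendix~\ref{app:free}.

\section{From nonnegative rank to extension complexity}\label{sec:second}

\begin{theorem}[Second reduction]\label{thm:second}
Let $M$ be a nonnegative integer $m\times n$ matrix without zero rows, where $m,n\ge1$. One can compute in polynomial time an inequality description of a rational polytope $P_M$ such that, for every $\K$,
\[
 \xc_\K(P_M)=\rk_\K(M)+36m+2n.
\]
\end{theorem}
\begin{proof}
Section~\ref{sec:polytope} defines $P_M$. Lemma~\ref{lem:upper} gives the upper bound and Lemma~\ref{lem:lower} the lower bound.
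\end{proof}

\subsection{The polytope}\label{sec:polytope}
Let $s\ge1$ be the largest row sum of $M$, and put $\Lambda=3s(s+1)$. From now on $j\in[m]$ indexes the rows of $M$, $p\in[n]$ indexes its columns, and $i\in\{1,2,3\}$ indexes three \emph{groups}. Group indices are read modulo $3$.

The coordinates are $\beta_p$, $\theta_i$, $a_{ij}$, $b_{ij}$, $\rho_{ij}$, and the coordinates $t_w$ introduced next. We call $(a_{ij},b_{ij},\rho_{ij})$ the \emph{square} $(i,j)$. The \emph{sides} of group $i$ are the $4m$ linear forms
\[
 G_i=\{a_{ij},\ b_{ij},\ \rho_{ij}-a_{ij},\ \rho_{ij}-b_{ij}:j\in[m]\}.
\]
The \emph{widths} of the groups are the linear forms
\begin{align*}
 W_1&=\{g-\theta_1:g\in G_1\}\cup\{\beta_p-\theta_1-\theta_2:p\in[n]\},\\
 W_i&=\{g-\theta_i:g\in G_i\}\qquad(i=2,3).
\end{align*}
The last $n$ members of $W_1$ are the \emph{$\beta$-widths}. Each width $w$ has its own coordinate $t_w$. Abbreviate
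\[
 \tau=\sum_{i,j}(\rho_{ij}-2\theta_i),\qquad \ell_{ij}=\max(0,\,a_{ij}+b_{ij}-\rho_{ij}).
\]
Let $C$ be the cone defined by
\begin{align}
 g&\ge0&&(g\in G_1\cup G_2\cup G_3),\label{eq:sides}\\
 t_w\ge0,\qquad w-t_w&\ge0&&(w\in W_1\cup W_2\cup W_3),\label{eq:widths}\\
 \theta_1+\theta_2+\theta_3&=\Lambda\tau,\label{eq:balance}\\
 (M\vc\beta)_j&\ge\ell_{1j}+\ell_{2j}+\ell_{3j}&&(j\in[m]).\label{eq:rows}
\end{align}
Each condition \eqref{eq:rows} stands for eight linear inequalities. The \emph{frame forms of group $i$} are the forms $g$ for $g\in G_i$, and $t_w$ and $w-t_w$ for $w\in W_i$. In total there are
\[
 12m+2(12m+n)=36m+2n
\]
frame forms. Let $\omega$ be their sum, and define
\[
 P_M=\{\vc z\in C:\omega(\vc z)=1\}.
\]
If $\omega$ vanishes at a point of $C$, then all sides, widths, and coordinates $t_w$ vanish there. The sides give $a_{ij}=b_{ij}=\rho_{ij}=0$, and the widths then give $\vc\theta=\vc0$ and $\vc\beta=\vc0$. Thus $\omega$ is positive on $C\setminus\{\vc0\}$, and $P_M$ is a polytope.

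\subsection{A factorization supplies a formulation}
The first lemma bounds the errors to be corrected and finds a group with room for them.

\begin{lemma}\label{lem:room}
At every point of $C$ we have $\tau\ge0$, $\beta_p\ge-\tau$ for every $p$, and $\ell_{1j}+\ell_{2j}+\ell_{3j}\le\tau$ for every $j$. Moreover, there is a group all of whose sides are at least $s(s+1)\tau$.
\end{lemma}
\begin{proof}
Put $d_{ij}=\rho_{ij}-2\theta_i$. This is the sum of the widths $a_{ij}-\theta_i$ and $\rho_{ij}-a_{ij}-\theta_i$, so $d_{ij}\ge0$. Hence $\tau=\sum_{i,j}d_{ij}\ge0$. Since $\rho_{i1}\ge0$, we have $-2\theta_i\le d_{i1}\le\tau$, and therefore $\beta_p\ge\theta_1+\theta_2\ge-\tau$.

The widths give $a_{ij},b_{ij}\le\rho_{ij}-\theta_i$, so $a_{ij}+b_{ij}-\rho_{ij}\le d_{ij}$. Thus $\ell_{ij}\le d_{ij}$, and summing over $i$ gives the bound by $\tau$. Finally, \eqref{eq:balance} gives an index $i$ with $\theta_i\ge\Lambda\tau/3=s(s+1)\tau$. All sides of group $i$ are at least $\theta_i$.
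\end{proof}

The second lemma rounds $\vc\beta$ to a nonnegative vector. It is an explicit error bound in the spirit of Hoffman's \cite{Hoffman}, and is proved in Appendix~\ref{app:rounding}.

\begin{lemma}\label{lem:rounding}
Let $\tau\ge0$, $\vc\beta\in\R^n$, and $\vc y\in\R^m$ satisfy $\vc\beta\ge-\tau\vc1$, $\vc y\ge\vc0$, and $M\vc\beta-\tau\vc1\le\vc y\le M\vc\beta$. Then some $\vc\beta'\ge\vc0$ satisfies
\[
 \vc0\le\vc y-M\vc\beta'\le s(s+1)\tau\vc1.
\]
\end{lemma}

\begin{lemma}\label{lem:upper}
We have $\xc_\K(P_M)\le\rk_\K(M)+36m+2n$.
\end{lemma}
\begin{proof}
Let $M=UV$ be a nonnegative factorization over $\K$ with inner dimension $r$. Introduce variables $\lambda_{ij}$ and $\vc h\in\R^r$. Keep \eqref{eq:widths}, \eqref{eq:balance}, and $\omega=1$, and replace \eqref{eq:sides} and \eqref{eq:rows} by
\begin{gather}
 \ell_{ij}\le\lambda_{ij}\le\min(a_{ij},b_{ij})\qquad(\text{all }i,j),\label{eq:lambda}\\
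 (M\vc\beta)_j=\lambda_{1j}+\lambda_{2j}+\lambda_{3j}+(U\vc h)_j\quad(\text{all }j),\qquad \vc h\ge\vc0.\label{eq:lift}
\end{gather}
Each condition \eqref{eq:lambda} consists of the four linear inequalities \eqref{eq:square}. The system has coefficients in $\K$ and size $12m+(24m+2n)+r$. We check that it projects onto $P_M$, using the identity
\begin{equation}\label{eq:length}
 \min(a_{ij},b_{ij})-\ell_{ij}=\min(a_{ij},\,b_{ij},\,\rho_{ij}-a_{ij},\,\rho_{ij}-b_{ij}).
\end{equation}

At any solution, \eqref{eq:lambda} and \eqref{eq:length} give \eqref{eq:sides}. Since $U\vc h\ge\vc0$, conditions \eqref{eq:lambda} and \eqref{eq:lift} give \eqref{eq:rows}. The projection therefore lies in $P_M$.

Conversely, take a point of $P_M$ and put $y_j=(M\vc\beta)_j-\ell_{1j}-\ell_{2j}-\ell_{3j}$. By \eqref{eq:rows} and Lemma~\ref{lem:room}, the hypotheses of Lemma~\ref{lem:rounding} hold. Let $\vc\beta'$ be the vector it provides, and put $\vc\delta=\vc y-M\vc\beta'$. Lemma~\ref{lem:room} gives a group $i_0$ whose sides are all at least $s(s+1)\tau$, and hence at least every $\delta_j$. Set
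\[
 \vc h=V\vc\beta',\qquad \lambda_{i_0j}=\ell_{i_0j}+\delta_j,\qquad \lambda_{ij}=\ell_{ij}\quad(i\ne i_0).
\]
Then \eqref{eq:lambda} follows from \eqref{eq:length} and $\vc\delta\ge\vc0$. Condition \eqref{eq:lift} holds because $\vc h\ge\vc0$ and $U\vc h=M\vc\beta'=\vc y-\vc\delta$.
\end{proof}

\subsection{A formulation supplies a factorization}
Put $\psi_j=(M\vc\beta)_j$, which is nonnegative on $C$ by \eqref{eq:rows}. Let $\vc v_p$ be the point with $\beta_p=1$ and all other coordinates zero. Then $\vc v_p\in C$ and
\begin{equation}\label{eq:designated}
 \psi_j(\vc v_p)=M_{jp}.
\end{equation}
These entries form the \emph{designated block}. We now find a fooling set with one entry for each frame form, every one of them incompatible with the whole designated block.

\begin{lemma}\label{lem:fooling}
One can assign to each frame form $\varphi$ an integer point $\vc z_\varphi\in C$ with $\varphi(\vc z_\varphi)=1$, so that
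\begin{enumerate}
\item $\varphi(\vc z_{\varphi'})\,\varphi'(\vc z_\varphi)=0$ for all distinct frame forms $\varphi,\varphi'$;
\item $\varphi(\vc v_p)\,\psi_j(\vc z_\varphi)=0$ for every frame form $\varphi$ and all $j,p$; and
\item each frame form and each $\psi_j$ vanishes at one of the assigned points.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varphi$ belong to group $i$. For a number $T\ge1$ specified below, the other two groups are set as follows, for every $j$:
\begin{gather*}
 \theta_{i+1}=a_{i+1,j}=b_{i+1,j}=\rho_{i+1,j}=0,\\
 \theta_{i-1}=a_{i-1,j}=b_{i-1,j}=T,\qquad\rho_{i-1,j}=2T.
\end{gather*}
These two groups have nonnegative sides, their widths $g-\theta_{i\pm1}$ are zero, and they contribute nothing to $\tau$ or to the right side of \eqref{eq:rows}. Every coordinate $t_w$ not mentioned below is zero. There are two types of points.

\emph{Type I: $\varphi$ is a side of the square $(i,j)$.} Put $T=\Lambda$, $\theta_i=0$, and $\vc\beta=T\vc1$. Put $\rho_{ij}=1$, and let $(a_{ij},b_{ij})$ be the vertex that Lemma~\ref{lem:cube}, with $N=2$, assigns to $\varphi$. Set the other squares of group $i$ to zero.

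Then $\tau=1$ and $\theta_1+\theta_2+\theta_3=\Lambda$, so \eqref{eq:balance} holds. The sides of group $i$ are nonnegative, and so are its widths $g-\theta_i=g$. The $\beta$-widths equal $T-\theta_1-\theta_2\ge0$. The right side of \eqref{eq:rows} is at most $1$, and the left side is at least $T$ because $M$ is an integer matrix without zero rows. Hence $\vc z_\varphi\in C$.

\emph{Type II: $\varphi$ is $t_w$ or $w-t_w$ for some $w\in W_i$.} Put $T=2m\Lambda+1$ and $\theta_i=-1$, and set all squares of group $i$ to zero. Put $\vc\beta=\vc0$ if $i=1$, and $\vc\beta=T\vc1$ otherwise. Every width in $W_i$ now equals $1$; for $i=1$ this includes the $\beta$-widths, since $\theta_2=0$. Let $(t_w)_{w\in W_i}$ be the vertex that Lemma~\ref{lem:cube}, with $N=|W_i|$, assigns to $\varphi$.

Then $\tau=2m$ and $\theta_1+\theta_2+\theta_3=T-1$, so \eqref{eq:balance} holds. The $\beta$-widths equal $1$ if $i=2$ and $0$ if $i=3$. The right side of \eqref{eq:rows} is zero. Hence $\vc z_\varphi\in C$.

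In both types $\varphi(\vc z_\varphi)=1$. We also have the following property:
\begin{equation}\label{eq:cyclic}
 \text{every frame form of group $i+1$ vanishes at every point assigned to group $i$.}
\end{equation}
Only the $\beta$-widths need checking. They belong to group $i+1$ when $i=3$, and then $\beta_p=T$, $\theta_1=0$, and $\theta_2=T$, so they vanish.

For the first assertion, any two distinct groups are of the form $i,i+1$, and \eqref{eq:cyclic} applies. Suppose that $\varphi$ and $\varphi'$ belong to the same group. If exactly one of them is a side, it vanishes at the type~II point of the other. If they are sides of different squares, each vanishes at the point of the other. If they are sides of the same square, or if neither is a side, Lemma~\ref{lem:cube} applies.

For the second assertion, the only frame forms that can be nonzero at $\vc v_p$ are the forms $w-t_w$ where $w$ is a $\beta$-width. Their points are type~II points of group $1$. At these points $\vc\beta=\vc0$, so every $\psi_j$ vanishes. This last fact and \eqref{eq:cyclic} give the third assertion.
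\end{proof}

\begin{lemma}\label{lem:lower}
We have $\xc_\K(P_M)\ge\rk_\K(M)+36m+2n$.
\end{lemma}
\begin{proof}
Let $S$ be the matrix of values of the frame forms and the $\psi_j$ at the points $\vc z_\varphi$ and $\vc v_p$. Dividing each point by its positive value of $\omega$ moves it into $P_M$ and only rescales a column of $S$. By the third assertion of Lemma~\ref{lem:fooling}, Lemma~\ref{lem:yannakakis} applies. It writes $S$ as a sum of at most $\xc_\K(P_M)$ terms over $\K$.

For each frame form $\varphi$, choose a term that is positive at $(\varphi,\vc z_\varphi)$. By the first assertion of Lemma~\ref{lem:fooling}, these $36m+2n$ terms are distinct. By the second, each of them is zero on the designated block. By \eqref{eq:designated}, the remaining terms restricted to that block sum to $M$, so there are at least $\rk_\K(M)$ of them.
\end{proof}

\begin{example}\label{ex:small}
Chistikov et al.\ \cite{CKMSW} exhibit a rational $6\times11$ matrix whose nonnegative rank is $5$ over $\R$ and $6$ over $\Q$. Clear its denominators. The resulting polytope $P_M$ has $21m+2n+3=151$ coordinates, and
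\[
 \xc_\R(P_M)=243,\qquad \xc_\Q(P_M)=244.
\]
\end{example}

\section{Proof of the Main Theorem}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:first} gives an $m\times n$ matrix $M$ and an integer $k_0$. Output $P_M$ and $k=k_0+36m+2n$. By Theorem~\ref{thm:second}, $\xc_\K(P_M)-k=\rk_\K(M)-k_0$. This difference is nonnegative, and it is zero exactly when the system is solvable over $\K$.
\end{proof}

\begin{corollary}\label{cor:field}
For every real algebraic number $\xi$ there is a rational polytope $P$ such that $\xc_\K(P)=\xc_\R(P)$ if and only if $\xi\in\K$. Moreover, there are a constant $c>0$ and rational polytopes $P$ of arbitrarily large extension complexity with $\xc_\Q(P)\ge(1+c)\xc_\R(P)$.
\end{corollary}
\begin{proof}
After an invertible rational affine change of $\xi$, we may assume that $\xi$ is the only root in $[0,1]$ of its minimal polynomial $g_0+g_1x+\cdots+g_Dx^D$. The system
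\[
 x_{l+1}=x_1x_l\quad(1\le l<D),\qquad g_0+g_1x_1+\cdots+g_Dx_D=0
\]
has $(\xi,\ldots,\xi^D)$ as its only solution in $[0,1]^D$. Theorem~\ref{thm:main} gives the first claim.

For the second, let $M$ and $k$ be obtained from $2x^2=1$ as in the preceding proof. Apply Theorem~\ref{thm:second} to the block-diagonal matrix with $N$ copies of $M$. The resulting polytope has extension complexity $Nk$ over $\R$ and at least $N(k+1)$ over $\Q$.
\end{proof}

By Lemma~\ref{lem:yannakakis} and Tarski's transfer principle, real algebraic coefficients always attain $\xc_\R(P)$ for a rational polytope. The real algebraic numbers therefore form the smallest field that suffices for all rational polytopes.

\begin{corollary}\label{cor:etr}
Given an inequality description of a rational polytope $P$ and an integer $k$, deciding whether $\xc_\R(P)\le k$ is $\exists\R$-hard, and in particular NP-hard.
\end{corollary}
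\begin{proof}
It is $\exists\R$-complete to decide whether a system of equations of the forms $x=1$, $x+y=z$, and $xy=1$ has a real solution with all variables in $[\frac12,2]$ \cite{AAM}. Rescale the variables to $[0,1]$ and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:h10}
Deciding whether $\xc_\Q(P)\le k$ for a rational polytope $P$ is equivalent, under computable many-one reductions, to deciding whether an integer polynomial has a rational zero.
\end{corollary}
\begin{proof}
Let $f\in\mathbb Z[x_1,\ldots,x_q]$ have degree at most $D$. To bound the unknowns we use a conic, adapting a device of R.~M.~Robinson (see \cite[Chapter~7]{Matiyasevich}). Consider the polynomial equations
\begin{equation}\label{eq:conic}
 y^Df(\vc x/y)=0,\qquad y^2+2z^2=1,
\end{equation}
with all unknowns in $[-1,1]$. A rational solution has $y\ne0$, so $\vc x/y$ is a rational zero of $f$. Conversely, let $\vc c$ be a rational zero. For rational $\eta$, the point
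\[
 (y,z)=\Bigl(\frac{2-\eta^2}{2+\eta^2},\ \frac{2\eta}{2+\eta^2}\Bigr)
\]
lies on the conic, and $y\to0$ as $\eta\to\sqrt2$. Taking $\vc x=y\vc c$ with $|y|$ small solves \eqref{eq:conic}.

Now rescale the unknowns to $[0,1]$. Introduce a variable for each monomial up to the degree of the system, defined by a quadratic equation from smaller monomials. These variables also lie in $[0,1]$. The result is a quadratic system that is solvable over $\Q$ exactly when $f$ has a rational zero, and Theorem~\ref{thm:main} applies.

In the other direction, the cases $\dim P\le0$ are trivial. Otherwise compute the slack matrix $S$ of $P$. By Lemma~\ref{lem:yannakakis}, we must decide whether $S=UV$ has a nonnegative rational solution with inner dimension $k$. Write each unknown entry as a sum of four rational squares, add the squares of the equations, and clear denominators.
\end{proof}

\begin{corollary}[Conditional consequence]\label{cor:conditional}
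If the existence of a rational zero of an integer polynomial is undecidable, as announced in \cite{H10}, then $\xc_\Q$ is not computable.
\end{corollary}
\begin{proof}
An algorithm for $\xc_\Q$ would decide that problem by Corollary~\ref{cor:h10}.
\end{proof}

\section{Conclusion}
Nonnegative rank reduces to extension complexity with a known additive shift, simultaneously over all subfields of $\R$. As a result, the smallest extended formulations of a rational polytope can require irrational coefficients, and any real algebraic number can be forced.

Our polytopes can be scaled to have integer vertices, but the construction does not produce $0/1$ polytopes. Is $\xc_\Q(P)=\xc_\R(P)$ when all vertices of $P$ lie in $\{0,1\}^d$? It also needs high dimension, as Example~\ref{ex:small} illustrates. What is the least dimension in which the two quantities differ?

The shift $36m+2n$ is larger than the rank it records, so the ratios we obtain are close to $1$. Can $\xc_\Q(P)/\xc_\R(P)$ be arbitrarily large?

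Finally, $P_M$ has at most $44m+2n$ facets, but we have no polynomial bound on its number of vertices. Does Corollary~\ref{cor:etr} remain true when the input lists both the facets and the vertices?

\parhead{AI disclosure.}
This paper was written by an AI system. Its proofs have not been independently refereed.

\appendix
\section{Proofs for the first reduction}

\subsection{Completions and roots}\label{app:completion}
\begin{proof}[Proof of Lemma~\ref{lem:completion}]
The identity block gives the lower bound. Suppose that a completion has nonnegative rank $|I|$. Its ordinary rank is then $|I|$, so $Z=XY$. Let $u[\mu]$ be the entry of $\vc r$ at $\mu$, and extend $u$ linearly to polynomials of degree at most two.

Columns (i) and (ii) show that $u[1]=1$ and that the entry of $\vc r$ at $\bar\mu$ is $1-u[\mu]$. Column (iii) then reads
\[
 \sum_\mu f_\mu^+u[\mu]+\sum_\mu f_\mu^-(1-u[\mu])=\sum_\mu f_\mu^-,
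\]
that is, $u[f]=0$. Subtracting the two prescribed products in column (iv) shows that $\vc r_{i\nu}$ has the entry $u[\nu]$ at $\mathsf a$. In the same way, column (v) shows that it has the entry $1-u[x_i\nu]$ at $\mathsf b$. Let $c_i\in\K\cap[0,1]$ be the value of the free entry in the $i$th column of type (vi). That column gives
\[
 u[x_i\nu]=c_i\,u[\nu]\qquad(\nu\in\{1,x_1,\ldots,x_q\}).
\]
Taking $\nu=1$ gives $u[x_i]=c_i$, and taking $\nu=x_l$ gives $u[x_ix_l]=c_ic_l$. Thus $u$ is evaluation at $\vc c$, and $f(\vc c)=u[f]=0$ for every equation $f$.

Conversely, let $\vc c\in(\K\cap[0,1])^q$ be a solution, and let $u$ be evaluation at $\vc c$. Fill in $X$ with the values just found. Give the free entries of columns (iv), (v), and (vi) the values $1-u[\nu]$, $u[x_i\nu]$, and $c_i$, respectively. All these values lie in $\K\cap[0,1]$, and $XY$ agrees with every prescribed entry of $Z$. Its other entries lie in $[0,B]$, because the entries of $X$ are at most $1$ and the column sums of $Y$ are at most $B$. The completion with $Z=XY$ equals
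$\left(\begin{smallmatrix}\mathrm{Id}\\X\end{smallmatrix}\right)\left(\begin{smallmatrix}\mathrm{Id}&Y\end{smallmatrix}\right)$, which is a nonnegative factorization with inner dimension $|I|$.
\end{proof}

\subsection{The gadget for a free entry}\label{app:free}
\begin{proof}[Proof of Lemma~\ref{lem:free}]
Fix $\gamma\in\K\cap[0,B]$ and put $\kappa=1-\gamma/B$. For each new row in \eqref{eq:gadget}, take the term that reproduces that row and also places a multiple of it in row $j$. The multiple is $\kappa$ for the first and third new rows, and $1-\kappa$ for the second and fourth. These four terms account for all new rows and columns, and contribute $\kappa B=B-\gamma$ at $(j,p)$. What remains is $A(\gamma)$. This proves the upper bound.

For the lower bound, take a factorization of $A'$ over $\K$. The diagonal of the new $4\times4$ block is a fooling set, so at least four terms are positive somewhere in that block. Such a term is zero in every old row other than $j$, because those rows vanish on the new columns. It is likewise zero in every old column other than $p$. Among the old positions it can therefore contribute only to $(j,p)$. Removing these terms and restricting to the old positions leaves a factorization of $A(\gamma)$ for some $\gamma\in\K\cap[0,B]$.
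\end{proof}

\section{Proofs for the second reduction}

\subsection{The two standard facts}\label{app:standard}
\begin{proof}[Proof of Lemma~\ref{lem:yannakakis}]
By Fourier--Motzkin elimination, a linear system over $\K$ that has a real solution has one in $\K$. Take a formulation of $P$ over $\K$ with inequalities $g_1\ge0,\ldots,g_r\ge0$. Each $\vc z_p$ then lifts to a solution $(\vc z_p,\vc w_p)$ with coordinates in $\K$.

By Farkas's lemma, on the affine space defined by the equations of the formulation we have
\[
 \varphi_j=c_{j0}+\sum_{l=1}^rc_{jl}g_l
\]
with all $c_{jl}\ge0$. These conditions on the multipliers form a linear system over $\K$, so we may take $c_{jl}\in\K$. Evaluating at a lift of a zero of $\varphi_j$ gives $c_{j0}=0$. Hence $\varphi_j(\vc z_p)=\sum_lc_{jl}\,g_l(\vc z_p,\vc w_p)$, a nonnegative factorization with inner dimension $r$.

Conversely, suppose that the slack matrix equals $UV$ over $\K$. Consider the equations of the affine hull of $P$, together with $\varphi_j(\vc x)=(U\vc h)_j$ for all $j$ and $\vc h\ge\vc0$. Every solution satisfies the facet inequalities, and each vertex lifts to a solution through its column of $V$. This is a formulation of $P$ whose size is the inner dimension.
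\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cube}]
Assign to $y_l$ the vertex with $l$ ones followed by zeros, and to $1-y_l$ the vertex with $l$ zeros followed by ones. If $l<l'$, then $y_{l'}$ vanishes at the vertex of $y_l$, and $1-y_{l'}$ vanishes at the vertex of $1-y_l$. Now compare $y_l$ with $1-y_{l'}$. If $l'\le l$, then $1-y_{l'}$ vanishes at the vertex of $y_l$. If $l'>l$, then $y_l$ vanishes at the vertex of $1-y_{l'}$.
\end{proof}

\subsection{Rounding to a nonnegative vector}\label{app:rounding}
\begin{proof}[Proof of Lemma~\ref{lem:rounding}]
Put $\beta'_p=\max(0,\,\beta_p-(s+1)\tau)$. Since $\beta_p\ge-\tau$, we have
\[
 -(s+1)\tau\le\beta'_p-\beta_p\le\tau,
\]
and the left inequality is an equality when $\beta'_p>0$. The left inequality gives
\[
 \vc y-M\vc\beta'\le M(\vc\beta-\vc\beta')\le s(s+1)\tau\vc1.
\]
It remains to show that $(M\vc\beta')_j\le y_j$ for each $j$. If $\beta'_p=0$ whenever $M_{jp}>0$, then $(M\vc\beta')_j=0\le y_j$. Otherwise some $p$ has $\beta'_p>0$ and $M_{jp}\ge1$. This column contributes at most $-(s+1)\tau$ to $(M\vc\beta')_j-(M\vc\beta)_j$, and the other columns together contribute at most $s\tau$. Hence $(M\vc\beta')_j\le(M\vc\beta)_j-\tau\le y_j$.
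\end{proof}

\end{document}
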